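\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
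\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\meas}{meas}

\title[Bad reduction of hyperk\"ahler varieties]{The N\'eron--Ogg--Shafarevich criterion fails for hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, and in both infinite series of known deformation types, we construct hyperk\"ahler varieties over $p$-adic fields that have unramified and crystalline cohomology but do not acquire good reduction over any finite extension. For $n\ge3$, the generalized Kummer variety of dimension $2n-2$ of an abelian surface $A$ has potentially good reduction if and only if $A$ does and $p\nmid n$. Whenever $p^2\mid n-1$, there is a counterexample of $K3^{[n]}$-type that is not even birational to a variety with potentially good reduction. Thus the smooth filling theorem of Koll\'ar, Laza, Sacc\`a and Voisin fails in mixed characteristic. We also answer a question of Schr\"oer: in characteristic $p$, the summation map $\Hilb^n(A)\to A$ is a quasifibration exactly when $p\mid n$.
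\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\QQ_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field $k=\FF_q$. A smooth proper variety $X/K$ has \emph{good reduction} if it is the generic fibre of a smooth proper algebraic space over $\cO$. We do not require this model or its special fibre to be projective. The variety has \emph{potentially good reduction} if it has good reduction over some finite extension. We call $X$ \emph{cohomologically good} if $H^*(X_{\bar K},\QQ_\ell)$ is unramified for $\ell\ne p$ and crystalline for $\ell=p$.

For an abelian surface $A$, let $s\colon\Hilb^n(A)\to A$ be the summation map and put $\Km^n(A)=s^{-1}(0)$. In characteristic zero this is Beauville's generalized Kummer variety \cite{Be}. It is hyperk\"ahler of dimension $2n-2$, and its deformation type is denoted $\Kum_{n-1}$.

\subsection*{What was known}
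The N\'eron--Ogg--Shafarevich criterion says that a cohomologically good abelian variety has good reduction \cite{ST}. A cohomologically good K3 surface has potentially good reduction if $p$ is large compared with its degree, and for all $p$ if one assumes a form of potential semistable reduction \cite{Ma,LM,CLL}. The Kummer surface of an abelian surface with good reduction has potentially good reduction even for $p=2$ \cite{LS,Ma2}.

In higher dimension, Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved the analogous statement over a complex disc. A projective degeneration of hyperk\"ahler manifolds with finite monodromy on $H^2$ can be filled in smoothly after a finite base change and a birational modification. (For the question without these two operations, see \cite{LN}.) Over $p$-adic fields, the monodromy of hyperk\"ahler varieties is studied in \cite{IIKTZ}. Good reduction, good reduction of a birational model, and unramified cohomology are treated as three separate conditions in \cite{FLTZ}. To my knowledge it was open whether they become equivalent after finite extension. A counterexample was known among Calabi--Yau threefolds \cite{CO}, for which the criterion already fails over a disc.

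In characteristic $p$, Schr\"oer \cite{Sch} showed that $\Km^2(A)$ is singular for $p=2$. He asked for which $p$, $n$ and $A$ the map $s$ is a \emph{quasifibration}, meaning that its generic fibre is not smooth. Fu and Li \cite[Proposition 6.5]{FL} gave a partial answer: $\Km^n(A)$ is smooth if $p\nmid n$.

\subsection*{Results}

\begin{mainthm}\label{A}
Let $A$ be an abelian surface over $K$ and let $n\ge3$. The following are equivalent.
\begin{enumerate}
\item $\Km^n(A)$ has potentially good reduction.
\item Over some finite extension of $K$, $\Km^n(A)$ is birational to a smooth proper variety that has trivial canonical bundle and good reduction.
\item $A$ has potentially good reduction and $p\nmid n$.
\end{enumerate}
\end{mainthm}

If $A$ has good reduction and its $n$-torsion is $K$-rational, then $\Km^n(A)$ is cohomologically good (see Section \ref{sec:count}). Every such $A$ therefore gives a counterexample to the criterion when $p\mid n$. The first examples are fourfolds, at $p=3$. Over a number field, $\Km^n(A)$ has bad reduction at every place dividing $n$, and no field extension removes it, even if $A$ has complex multiplication. The failure persists on a $p$-adic open subset of a complete family, and so occurs in Picard number one (Corollary \ref{open}).

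In the other infinite series the failure is stronger. It affects every smooth proper birational model, whatever its canonical bundle.

\begin{mainthm}\label{B}
Let $p$ be a prime and let $n\ge2$ satisfy $p^2\mid n-1$. There are a finite extension $K/\QQ_p$ and a cohomologically good projective hyperk\"ahler variety $X/K$ of $K3^{[n]}$-type with the following property. For every finite extension $K'/K$, no smooth proper $K'$-variety birational to $X_{K'}$ has good reduction.
\end{mainthm}

Theorem \ref{A} rests on the answer to Schr\"oer's question. Recall that $A$ is \emph{superspecial} if the $p$-th power operation on $\Lie A$ is zero.

\begin{mainthm}\label{C}
Let $A$ be an abelian surface over an algebraically closed field of characteristic $p$. The map $s\colon\Hilb^n(A)\to A$ is smooth if $p\nmid n$, and has no smooth fibre if $p\mid n$.

Suppose $n=pm$. The singular points of $\Km^n(A)$ are the subschemes invariant under translation by some subgroup scheme $\mu_p$ or $\alpha_p$ of $A$. The singular locus has dimension $2m-1$ if $A$ is superspecial, and $2m-2$ otherwise. The variety $\Km^n(A)$ is normal unless $n=p=2$ and $A$ is superspecial.
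\end{mainthm}

One singular model does not rule out good reduction, as the case $n=2$ shows. We need obstructions that do not depend on the model.

For Theorem \ref{A} we use $p$-adic volume, following Weil and Batyrev \cite{Ba}. Its motivic analogue is used as an obstruction to smooth fillings in \cite{LN}. The singularities in Theorem \ref{C} absorb a definite amount of cohomology, and we show that they carry too little volume to account for it.

For Theorem \ref{B} we use a K3 surface with a primitive polarization that becomes divisible by $p$ on the special fibre. That divisibility can jump in this way is known; see \cite{MP}. The associated compactified Jacobian carries a Brauer class that would extend to every smooth proper model, but is nonzero at a rational point.

We make no claim about $K3^{[n]}$-type when $n-1$ is squarefree. We also do not prove that every variety of type $\Kum_{n-1}$ has bad reduction at the primes dividing $n$.

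\section{The summation map in characteristic $p$}\label{sec:sum}

In this section $A$ is an abelian surface over an algebraically closed field of characteristic $p$. Put $M=\Hilb^n(A)$ and $V=\Km^n(A)$. The variety $M$ is smooth of dimension $2n$ \cite[\S7.4]{BK}. Since $s(Z+a)=s(Z)+na$, all closed fibres of $s$ are isomorphic. Hence $s$ is flat, and $V$ is a local complete intersection of dimension $2n-2$. It is connected by \cite[\S10]{Sch}.

Fix a nonzero invariant $2$-form $\omega$ on $A$. The map $D\mapsto i_D\omega$ identifies $\Lie A$ with the space of invariant $1$-forms. Let $D_M$ be the vector field on $M$ induced by $D\in\Lie A$.

\begin{lemma}\label{moment}
There is an everywhere nondegenerate $2$-form $\sigma$ on $M$ such that
\[
i_{D_M}\sigma=s^*(i_D\omega)\qquad\text{for all }D\in\Lie A.
\]
\end{lemma}

\begin{proof}
We check that Beauville's construction works in every characteristic. The form $\sum_i \mathrm{pr}_i^*\omega$ descends to a nondegenerate form $\sigma$ on the locus of reduced subschemes. The identity holds there, because an invariant $1$-form $\eta$ pulls back to $\sum_i\mathrm{pr}_i^*\eta$ under $A^n\to A$.

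It remains to check regularity and nondegeneracy in codimension one. There a subscheme has at most one double point and is otherwise reduced, so we may assume $n=2$. In suitable \'etale coordinates, $\omega=u\,dx\wedge dy$ and the universal subscheme is
\[
x^2-e_1x+e_2=0,\qquad y=b_0+b_1x,
\]
where $e_1,e_2,b_0,b_1$ are coordinates on $M$. Denoting values at the two points by subscripts, we have $\sigma=\sum_i u_i\,dx_i\wedge(db_0+x_i\,db_1)$. On the universal subscheme, $u$ and $ux$ are $\cO_M$-linear combinations of $1$ and $x$. Moreover $\sum dx_i=de_1$ and $\sum x_i\,dx_i=e_1de_1-de_2$. So $\sigma$ is regular. Its Pfaffian is $\pm u_1u_2\,de_1\wedge de_2\wedge db_0\wedge db_1$, which vanishes nowhere.
\end{proof}

For $Z\in M$ put $\fg_Z=\{D\in\Lie A: D_M(Z)=0\}$ and $c(Z)=\dim\fg_Z$. By Lemma \ref{moment}, $c(Z)$ is the corank of $ds$ at $Z$.

\begin{lemma}\label{fixed}
Let $G\subset A$ be a connected finite subgroup scheme of order $h$. Let $\varphi\colon A\to B=A/G$ be the quotient, and let $\psi\colon B\to A$ be the isogeny of degree $h^3$ with $\psi\varphi=[h]$. The fixed scheme $M^G$ is empty unless $h\mid n$. If $h\mid n$, then $Z'\mapsto\varphi^{-1}(Z')$ is an isomorphism $\Hilb^{n/h}(B)\to M^G$, and $s|_{M^G}=\psi\circ s_B$. In particular $\dim(M^G\cap V)=2n/h-2$.
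\end{lemma}

\begin{proof}
The description of $M^G$ is descent of closed subschemes along the $G$-torsor $\varphi$, over an arbitrary base. Thus $M^G$ is smooth, and the formula for $s$ can be checked on closed points. It holds there because the cycle of $\varphi^{-1}(\varphi(a))$ is $h[a]$.
\end{proof}

\begin{lemma}\label{zero}
If $D\ne0$, the zero scheme of $D_M$ is a closed subscheme of $M^G$ for some connected subgroup scheme $G$ of order $p$.
\end{lemma}

\begin{proof}
The ideal of the zero scheme is locally generated by the functions $D_M(f)$. So all the vector fields $D_M^{p^i}$ vanish on it. The nonzero commutative restricted Lie algebra generated by $D$ contains a line stable under the $p$-th power operation. This line is $\Lie G$ for a subgroup $G\cong\mu_p$ or $\alpha_p$. As $G$ has height one, $M^G$ is the zero scheme of $\Lie G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
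By Lemmas \ref{moment} and \ref{zero}, the nonsmooth locus of $s$ is $\bigcup_G M^G$, where $G$ runs over the connected subgroups of order $p$. There is at least one such $G$. By Lemma \ref{fixed}, the union is empty if $p\nmid n$, and surjects onto $A$ if $n=pm$.

The groups $G$ correspond to the points of $\PP(\Lie A)$ with $D\wedge D^{[p]}=0$. In coordinates this equation reads $x(cx^p+dy^p)=y(ax^p+by^p)$, where $a,b,c,d$ are the matrix entries of the $p$-th power operation. If $A$ is not superspecial there are finitely many solutions, so $\dim\Sing V=2m-2$.

If $A$ is superspecial, every point of $\PP^1$ is a solution. The points $\varphi^{-1}(Z')$ with $Z'$ reduced form a nonempty open subset of $M^G\cap V$, and each of them determines $G$. Hence $\dim\Sing V=2m-1$. Normality follows from Serre's criterion, because $n-m\ge2$ unless $n=p=2$.
\end{proof}

For the rest of this section let $n=pm$. We need two facts about local equations. If a function has vanishing differential at a point, its \emph{Hessian} there is the matrix of second partial derivatives. This matrix is symmetric, and it is alternating when $p=2$.

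\begin{lemma}\label{hessian}
There are local coordinates $y_1,y_2$ at $0\in A$ with the following property. Let $Z\in V$, and let $y$ be a nonzero linear combination of $y_1,y_2$ with $d(s^*y)(Z)=0$. Then the Hessian of $s^*y$ at $Z$ has rank at least $2(n-m)$. The coordinates can be chosen over any field of definition of $A$.
\end{lemma}

\begin{proof}
Let $\eta=i_D\omega$ be the invariant form that agrees with $dy$ at $0$. Then $D_M(Z)=0$. The kernel of the linear part of $D_M$ at $Z$ is the tangent space of its zero scheme. This has dimension at most $2m$, by Lemmas \ref{fixed} and \ref{zero}. By Lemma \ref{moment}, the linear part of $s^*\eta$ at $Z$ has rank at least $2(n-m)$. The Hessian is the linear part of $s^*dy$, so it remains to compare $dy$ with $\eta$.

Suppose $p$ is odd. Invariant forms are closed, so after a quadratic change of coordinates each $dy_i$ is invariant modulo $\fm_0^2\Omega^1_A$. The two linear parts then agree.

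If $p=2$, take any coordinates, and complete $y$ to a coordinate system $y,y'$. Since $s^*y\in\fm_Z^2$, the only term of $dy-\eta$ that contributes to the linear part at $Z$ is a multiple of $y'\,dy'$. It contributes a matrix of rank at most one. So the Hessian has rank at least $2(n-m)-1$, and its rank is even.
\end{proof}

\begin{lemma}\label{mult}
Let $G$ be connected of order $p$, and let $Z=\varphi^{-1}(Z')\in V$ with $Z'$ reduced. Then $c(Z)=1$. Choose coordinates $y,y'$ at $0\in A$ with $d(s^*y)(Z)=0$. Let $g$ be the restriction of $s^*y$ to the smooth formal germ $W=\{s^*y'=0\}$ at $Z$, and let $(\partial g)$ be the ideal of its partial derivatives. Then
\[
g\notin(\partial g)+\fm^{p^3+1}.
\]
\end{lemma}

\begin{proof}
The local rings of $Z$ have length $p$. So $Z$ is not invariant under the Frobenius kernel of $A$, and $\fg_Z=\Lie G$. Write $dy=a\eta+b\,dy'$, with $\eta$ as in the preceding proof. By Lemma \ref{moment}, the section $s^*\eta$ of $\Omega^1_M$ vanishes on $M^G$. Hence $(\partial g)$ vanishes on the scheme $M^G\cap W$.

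If the assertion fails, then $s^*y\in(s^*y')+\fm^{p^3+1}$ in $\widehat\cO_{M^G,Z}$. Since $Z'$ is reduced, $s_B$ is smooth at $Z'$ and has a formal section through it. Restricting to this section gives
\[
\psi^*y\in(\psi^*y')+\fm^{p^3+1}\quad\text{in }\widehat\cO_{B,s_B(Z')}.
\]
The ideal $I=(\psi^*y,\psi^*y')$ has colength at most $\deg\psi=p^3$, so $\fm^{p^3+1}\subset\fm I$. By Nakayama's lemma $I$ is principal. This is impossible for a proper ideal of finite colength in a two-dimensional local ring.
\end{proof}

\section{The volume of the singular locus}\label{sec:vol}

In this section $n=pm\ge3$, so that $n-m\ge2$. Put
\[
d=2n-2,\qquad w=n+m-2<d.
\]
Let $A_0$ be an abelian surface over $k$ and let $V=\Km^n(A_0)$. Let $\cX$ be any flat projective $\cO$-scheme with special fibre $V$ whose generic fibre $X$ is smooth with trivial canonical bundle.

By Theorem \ref{C}, $V$ is geometrically integral and $\cX$ is normal. The sheaf $\omega_{\cX/\cO}$ is invertible and trivial on $X$. It is therefore trivial, because $V$ is a principal prime divisor. Fix a generator $\Omega$.

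Let $K_r/K$ be the unramified extension of degree $r$. Write $\cO_r$ for its ring of integers, $\fp=\pi\cO_r$, $v$ for its normalized valuation, and $Q=q^r$. Haar measure gives $\cO_r$ measure $1$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $r\to\infty$.

\begin{proposition}\label{volume}
We have
\[
\Bigl|\,Q^d\int_{X(K_r)}|\Omega|-\#V(\FF_Q)\Bigr|\le(p^3+o(1))\,Q^w.
\]
\end{proposition}

\begin{proof}
For $Z\in V(\FF_Q)$, let $\mu(Z)$ be $Q^d$ times the $|\Omega|$-volume of the set of points of $X(K_r)=\cX(\cO_r)$ that reduce to $Z$. At smooth points $\mu(Z)=1$. There are $O(Q^{2m-1})=o(Q^w)$ singular points. So it suffices to prove
\begin{equation}\label{goal}
\sum_{Z\in(\Sing V)(\FF_Q)}\mu(Z)\le(p^3+o(1))\,Q^w.
\end{equation}

\emph{Step 1: a precision independent of $r$ and $Z$.}
Since $X$ is smooth, the $d$-th Fitting ideal of $\Omega^1_{\cX/\cO}$ contains $\pi^h$ for some $h\ge0$. Put $j_0=2h+2$. Suppose that the completed local ring of $\cX_{\cO_r}$ at $Z$ is presented as $\cO_r[[x_1,\dots,x_{d+b}]]/(f_1,\dots,f_b)$. We claim that
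\begin{equation}\label{precision}
\mu(Z)=Q^{d+bj_0}\meas\{x\in\fp^{\oplus(d+b)}:f(x)\equiv0\bmod\pi^{j_0}\}.
\end{equation}
Up to a unit, $\Omega$ is the residue form $dx/(df_1\wedge\dots\wedge df_b)$. Hence $Q^{-d}\mu(Z)$ is the density at $0$ of the measure $f_*(dx)$.

If $f(x)\equiv0\bmod\pi^{j_0}$, some maximal minor of the Jacobian matrix at $x$ has valuation at most $h$. Put that matrix in Smith normal form. The components of $f(x+\pi^{h+1}t)-f(x)$ become $\pi^{h+1+a_i}(t_i+\pi R_i(t))$, where $a_i\le h$ and the $R_i$ are restricted power series over $\cO_r$. So $f$ sends Haar measure on the ball $x+\pi^{h+1}\cO_r^{d+b}$ to a multiple of Haar measure on a lattice containing $\pi^{j_0}\cO_r^b$. The density of $f_*(dx)$ is therefore constant on $\pi^{j_0}\cO_r^b$, which proves \eqref{precision}.

\emph{Step 2: oscillatory integrals.}
Let $\chi$ be an additive character of $K_r$ that is trivial on $\cO_r$ but not on $\pi^{-1}\cO_r$. For $F\in\cO_r[[x_1,\dots,x_N]]$ and $j\ge2$, put
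\[
I_j(F)=\int_{\fp^{\oplus N}}\chi(\pi^{-j}F(x))\,dx.
\]
If the linear part of $F$ is nonzero modulo $\pi$, then $F$ is uniformly distributed on $F(0)+\fp$, so $I_j(F)=0$. Otherwise, let $\rho$ be the rank of the Hessian of $F$ modulo $\pi$. We claim that
\begin{equation}\label{osc}
|I_j(F)|\le Q^{-N-\rho(j-2)/2}.
\end{equation}
A symmetric matrix of rank $\rho$ has an invertible principal $\rho\times\rho$ block. Let $u$ be the corresponding variables. Give the other variables fixed values in $\fp$, and call the resulting series $F_1(u)$. Then
\[
|I_j(F_1)|^2=\int_{\fp^{\oplus\rho}}\int_{\fp^{\oplus\rho}}\chi\bigl(\pi^{-j}(F_1(u+t)-F_1(u))\bigr)\,du\,dt.
\]
Let $a\ge1$ be the least valuation of a coordinate of $t$. The series $\pi^{-a}(F_1(u+t)-F_1(u))$ has integral coefficients, and its linear part in $u$ is nonzero modulo $\pi$. So the inner integral vanishes if $j-a\ge2$. This gives $|I_j(F_1)|^2\le Q^{-\rho(j-1)}Q^{-\rho}$. Integrating over the other $N-\rho$ variables proves \eqref{osc}.

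\emph{Step 3: a bound at every point.} We claim that
\begin{equation}\label{crude}
\mu(Z)\le j_0\,Q^{c(Z)}.
\end{equation}
By flatness, there is a presentation as in Step 1 with $2n$ variables in which $f_1,f_2$ lift the functions $s^*y_1,s^*y_2$ of Lemma \ref{hessian}. Orthogonality of characters turns \eqref{precision} into
\[
\mu(Z)=Q^{2n-2}\sum_{\lambda\in(\pi^{-j_0}\cO_r/\cO_r)^2}\ \int_{\fp^{\oplus2n}}\chi(\lambda_1f_1+\lambda_2f_2)\,dx.
\]
The $Q^2$ terms with $\pi\lambda=0$ contribute $1$ in total. Any other $\lambda$ has the form $\pi^{-j}(a_1,a_2)$ with $2\le j\le j_0$ and $(a_1,a_2)\not\equiv0\bmod\pi$.

By Step 2, such a term vanishes unless the reduction of $(a_1,a_2)$ lies in the kernel of $ds_Z^*$, which has dimension $c(Z)$. For each $j$ this leaves $(Q^{c(Z)}-1)Q^{2(j-1)}$ values of $\lambda$. For these, Lemma \ref{hessian} gives $\rho\ge2(n-m)\ge4$. By \eqref{osc}, each contributes at most $Q^{-2-2(j-2)}$ in absolute value. Thus $\mu(Z)\le1+(j_0-1)(Q^{c(Z)}-1)$, which implies \eqref{crude}.

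\emph{Step 4: a sharper bound.} If $Z$ is as in Lemma \ref{mult}, we claim that
\begin{equation}\label{sharp}
\mu(Z)\le p^3(Q+j_0).
\end{equation}
Since $c(Z)=1$, we can use a linear combination of $f_1,f_2$ to eliminate one variable. This leaves one equation $g$ in $d+1$ variables, whose reduction $\bar g$ is the function of Lemma \ref{mult}. Restriction to a hyperplane lowers the rank of a Hessian by at most $2$. So we can split the variables as $(u,z)$, with $u=(u_1,u_2)$, in such a way that the Hessian of $\bar g$ in $u$ is invertible.

Solve $\partial g/\partial u=0$ for $u$ as a power series in $z$, and translate $u$ by the solution. We then have
\[
g\equiv g_0(z)\bmod(u)^2,\qquad(\partial g/\partial u_1,\partial g/\partial u_2)=(u).
\]
By Lemma \ref{mult}, $\bar g_0$ has a nonzero term of degree at most $p^3$. Hence $g_0(\pi t)=\pi^eP(t)$, where $e\le p^3$ and $P$ reduces to a nonzero polynomial of degree at most $e$. Such a polynomial vanishes on at most a proportion $p^3/Q$ of $\FF_Q^{d-1}$. So $v(g_0(z))\le p^3$ outside a proportion at most $p^3/Q$ of $\fp^{\oplus(d-1)}$.

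Now fix $z$, and let $q_z(u)$ be the quadratic part of $g(u,z)$. Its bilinear form is unimodular. Successive substitutions therefore remove all higher terms in $u$, also when $p=2$. These substitutions preserve the measure on $\fp^{\oplus2}$, so we may assume $g=g_0(z)+q_z(u)$.

The form $q_z$ is equivalent either to $u_1u_2$ or to the norm form of the unramified quadratic extension. Consider the image under $q_z$ of Haar measure on $\fp^{\oplus2}$. In the first case its density at $a\in\fp$ is $(v(a)-1)(1-Q^{-1})$. In the second case the density is $1+Q^{-1}$ for even $v(a)$, and $0$ for odd $v(a)$. In both cases
\[
Q^{j_0}\meas\{u\in\fp^{\oplus2}:q_z(u)\equiv a\bmod\pi^{j_0}\}\le\min(v(a),j_0).
\]
Now \eqref{precision} gives
\[
\mu(Z)\le Q^d\int_{\fp^{\oplus(d-1)}}\min\bigl(v(g_0(z)),j_0\bigr)\,dz\le Q\,(p^3+j_0p^3/Q),
\]
which is \eqref{sharp}.

\emph{Step 5: summation.}
The points with $c(Z)=2$ are those fixed by the Frobenius kernel. By Lemma \ref{fixed} they form a set that is empty or has dimension $2n/p^2-2\le m-2$. By \eqref{crude} they contribute $O(Q^m)=o(Q^w)$.

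The points with $c(Z)=1$ contribute $O(Q^{1+\dim\Sing V})$. We have $w-2m=n-m-2\ge0$. By Theorem \ref{C}, this contribution is $o(Q^w)$ unless $A_0$ is superspecial and $n-m=2$.

In the remaining case $(p,m)$ is $(3,1)$ or $(2,2)$, and $w=2m$. A point with $c(Z)=1$ determines a pair $(G,Z')$ defined over $\FF_Q$. There are at most $Q+1$ choices for $G$. As $A_0$ has no points of order $p$, the isogeny $\psi$ is injective on points, so $s_B(Z')=0$.

If $m=1$, then $Z'$ is the origin. If $m=2$, the reduced $Z'$ give distinct points of $(B/\pm1)(\FF_Q)$. By the Weil bounds there are at most $(1+o(1))Q^2$ of these, uniformly in $G$. The nonreduced $Z'$ are the $Q+1$ tangent directions at the origin, and by \eqref{crude} they contribute $O(Q^3)=o(Q^w)$ in total.

In both cases there are at most $(1+o(1))Q^{2m-1}$ pairs with $Z'$ reduced. Applying \eqref{sharp} to them proves \eqref{goal}.
\end{proof}

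\section{Proof of Theorem \ref{A}}\label{sec:count}

Let $T$ be an algebraic space of finite type over $k$. We can write $\#T(\FF_{q^r})=\sum_\gamma c_\gamma\gamma^r$ uniquely, with finitely many distinct Weil numbers $\gamma\in\mathbb C$ and nonzero integers $c_\gamma$. Put
\[
P(T)=\sum_\gamma c_\gamma t^{\mathrm{wt}(\gamma)},\qquad\text{where }|\gamma|=q^{\mathrm{wt}(\gamma)/2}.
\]
If $T$ is smooth and proper, Deligne's weight bounds and Poincar\'e duality give $P(T)=\sum(-1)^ib_i(T)t^i$. The same holds for quotients of smooth projective varieties by finite groups. For such varieties in characteristic zero we define $P$ by this last formula.

Let $\alpha=(\alpha_1,\dots,\alpha_l)$ be a partition of $n$ with $l=l(\alpha)$ parts, of which $a_i$ are equal to $i$. Let $\delta(\alpha)$ be the greatest common divisor of the parts. For an abelian surface $A$ put
\[
B_\alpha=\Bigl\{x\in A^l:\sum\alpha_jx_j=0\Bigr\}\cong A^{l-1}\times A[\delta(\alpha)].
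\]
The group $\Gamma=\prod_i\mathfrak S_{a_i}$ acts on $B_\alpha$. It preserves each geometric component, because these are fibres of the invariant map $x\mapsto\sum(\alpha_j/\delta(\alpha))x_j$. As a representation of $\Gamma$, the cohomology of each component is the exterior algebra on $H^1(A)\otimes(\QQ^l/\QQ\alpha)$. So each component of $B_\alpha/\Gamma$ has the polynomial
\[
R_\alpha(t)=P(A^l/\Gamma)/P(A).
\]
This polynomial is monic of degree $4(l-1)$. It does not depend on $A$ or on the characteristic.

In characteristic zero, G\"ottsche and Soergel \cite{GS} proved that
\begin{equation}\label{GS}
P(\Km^n(A))=\sum_\alpha\delta(\alpha)^4\,t^{2(n-l(\alpha))}R_\alpha(t).
\end{equation}
More precisely, algebraic correspondences identify $H^*(\Km^n(A))$ with a sum of shifted Tate twists of the groups $H^*(B_\alpha)^\Gamma$; see \cite{dCM}. It follows that $\Km^n(A)$ is cohomologically good when $A$ has good reduction and its $n$-torsion is $K$-rational.

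\begin{lemma}\label{count}
For an abelian surface $A_0$ over $k$,
\[
P(\Km^n(A_0))=\sum_\alpha\#A_0[\delta(\alpha)](\bar k)\;t^{2(n-l(\alpha))}R_\alpha(t).
\]
\end{lemma}

\begin{proof}
We follow G\"ottsche's point count \cite{Go}. The generating series for ideals of finite colength in $\FF_Q[[x,y]]$ is $\prod_{i\ge1}(1-Q^{i-1}T^i)^{-1}$; see \cite{ES,Go}. Apply this at each closed point $x$ of $A_0\otimes\FF_Q$. In the completed monoid ring of effective zero-cycles we obtain
\[
\sum_Z[\mathrm{cycle}(Z)]=\prod_{i\ge1}\prod_x\bigl(1-Q^{(i-1)\deg x}[ix]\bigr)^{-1}=\prod_{i\ge1}\ \sum_{z\ge0}Q^{(i-1)\deg z}[iz].
\]
Here $Z$ runs over finite subschemes and $z$ over effective zero-cycles. Keeping the cycles of degree $n$ and sum zero gives
\[
\#\Km^n(A_0)(\FF_Q)=\sum_\alpha Q^{n-l(\alpha)}\,\#V_\alpha(\FF_Q),
\]
where $V_\alpha=\{(z_i)\in\prod_i\Sym^{a_i}A_0:\sum_i i\,s(z_i)=0\}$. The map $B_\alpha/\Gamma\to V_\alpha$ is bijective on geometric points, so the two schemes have the same point counts. The formula follows.
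\end{proof}

\begin{theorem}\label{smoothing}
Let $n=pm\ge3$. Let $\cX$ be a flat projective $\cO$-scheme with special fibre $V=\Km^n(A_0)$, whose generic fibre $X$ is hyperk\"ahler of type $\Kum_{n-1}$. Then there is no finite extension of $K$ over which $X$ is birational to a smooth proper variety with trivial canonical bundle and good reduction.
\end{theorem}

\begin{proof}
The hypotheses are stable under finite extension of $K$. So suppose that $\cY/\cO$ is a smooth proper algebraic space whose generic fibre $Y$ is birational to $X$ and has trivial canonical bundle. Let $Y_0$ be its special fibre.

The form $\Omega$ corresponds to $\pi^a$ times a generator of $\omega_{\cY/\cO}$, for some $a\in\ZZ$. Proper closed subvarieties have measure zero, so
\[
Q^d\int_{X(K_r)}|\Omega|=Q^{-a}\,\#Y_0(\FF_Q).
\]
This is Weil's formula. It holds for algebraic spaces because $Y(K_r)=\cY(\cO_r)$, and each residue disc can be computed in an \'etale chart with trivial residue field extension. Both $V$ and $Y_0$ are geometrically irreducible of dimension $d>w$. Proposition \ref{volume} therefore gives first $a=0$, and then
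\begin{equation}\label{upper}
|E_r|\le(p^3+o(1))\,q^{rw},\qquad\text{where }E_r=\#Y_0(\FF_{q^r})-\#V(\FF_{q^r}).
\end{equation}

We have $P(Y_0)=P(Y)$ by smooth proper base change. Also $P(Y)=P(X)$, because birational smooth proper varieties with trivial canonical bundle have equal Betti numbers in characteristic zero (Batyrev, Kontsevich; see \cite{Ba,DL}). By \eqref{GS} and Lemma \ref{count},
\[
P(Y_0)-P(V)=\sum_\alpha\bigl(\delta(\alpha)^4-\#A_0[\delta(\alpha)](\bar k)\bigr)\,t^{2(n-l(\alpha))}R_\alpha(t).
\]
Only partitions with $p\mid\delta(\alpha)$ contribute. The term for $\alpha$ has degree $2(n+l(\alpha)-2)$, and the unique contributing partition with the most parts is $(p,\dots,p)$. So the coefficient of $t^{2w}$ is
\[
\kappa=p^4-\#A_0[p](\bar k)\ge p^4-p^2>p^3.
\]

Write $E_r=\sum c_\gamma\gamma^r$ with distinct $\gamma$ and nonzero $c_\gamma$. By \eqref{upper}, the series $\sum E_rT^r$ has no pole in $|T|<q^{-w}$. Thus $|\gamma|\le q^w$ for all $\gamma$. The $c_\gamma$ with $|\gamma|=q^w$ add up to $\kappa$. By simultaneous approximation, there is a sequence $r\to\infty$ along which $(\gamma/q^w)^r\to1$ for all these $\gamma$. Along this sequence $E_r/q^{rw}\to\kappa$, contradicting \eqref{upper}.
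\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose $A$ extends to an abelian scheme $\mathcal A/\cO$. The summation map $\Hilb^n(\mathcal A/\cO)\to\mathcal A$ is flat by the fibrewise criterion. Its zero fibre $\Km^n(\mathcal A)$ is thus a flat projective model of $\Km^n(A)$, with special fibre $\Km^n(\mathcal A_k)$. It is smooth if $p\nmid n$, by Theorem \ref{C}. So (3) implies (1), and clearly (1) implies (2).

Assume (2), and let $Y$ be the variety it provides. The birational map from $\Km^n(A)$ to $Y$ is an isomorphism in codimension one, so it identifies the second cohomology groups. The Galois module $H^2(\Km^n(A)_{\bar K},\QQ_\ell)$ contains $\bigwedge^2H^1(A_{\bar K},\QQ_\ell)$ by \cite{Be}. For $\ell\ne p$, the nilpotent monodromy operator on $H^1$ therefore acts as zero on $\bigwedge^2H^1$. Since $\mathfrak{sl}_4$ acts faithfully on $\bigwedge^2$, this operator is zero. Hence $A$ has potentially good reduction \cite{ST}. After extending $K$, Theorem \ref{smoothing} applied to $\Km^n(\mathcal A)$ shows that $p\nmid n$.
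\end{proof}

\begin{corollary}\label{open}
Let $p\mid n$ and $n\ge3$, and fix $\ell\ne p$. For a suitable $K$ there is a locally complete family of polarized varieties of type $\Kum_{n-1}$, over a smooth base $T$, with the following property. Over a nonempty open subset of $T(K)$, the fibres have unramified $\ell$-adic cohomology and do not have potentially good reduction. Some of these fibres have geometric Picard number one.
\end{corollary}

\begin{proof}
Take $A$ with good reduction and rational $n$-torsion. Embed $\Km^n(\mathcal A)$ in $\PP^N_\cO$ by a complete very ample linear system, and let $\mathcal H$ be the corresponding projective Hilbert scheme. Polarized deformations of hyperk\"ahler varieties in characteristic zero are unobstructed. So a neighbourhood $T$ of $[\Km^n(A)]$ in $\mathcal H_K$ is smooth and carries a locally complete family.

The reduction map $\mathcal H(K)\to\mathcal H(k)$ is locally constant. Theorem \ref{smoothing} therefore applies to all nearby $K$-points. The $\ell$-adic Galois representations of the fibres are locally constant by Kisin \cite{Ki}. Finally, the geometric Picard number exceeds one only on a countable union of proper closed subvarieties of $T$, and their $K$-points have measure zero.
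\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection{A birational obstruction}
We use two published results.
\begin{itemize}
\item \emph{Abhyankar's theorem} \cite{Ab}. Let $R_0$ be a regular local ring of dimension $\delta\ge2$. Suppose a discrete valuation ring $R$ with the same fraction field dominates $R_0$, and the residue field extension has transcendence degree $\delta-1$. Then the residue field of $R$ is $F(t)$, where $F$ contains the residue field of $R_0$ and $t$ is transcendental over $F$.
\item \emph{Purity} (\v Cesnavi\v cius \cite{Ce}). If $U$ is a regular integral noetherian scheme, then $H^2(U,\mathbb G_m)$ is the intersection of the groups $\Br(\cO_{U,u})$ over the points $u$ of codimension one. The intersection is taken in the Brauer group of the function field.
\end{itemize}
Below, $\Br$ denotes $H^2(-,\mathbb G_m)$.

\begin{lemma}\label{obstruction}
Let $X/K$ be smooth, proper and geometrically integral. Let $\cJ$ be a smooth $\cO$-scheme of finite type whose generic fibre is a dense open subset of $X$. Assume that its special fibre $J_0$ is geometrically integral and not geometrically ruled. Let $\beta\in\Br(X)$ be a class whose restriction to $\cJ_K$ extends to $\cJ$. If $X$ is birational to a variety with good reduction, then $\beta(x)=0$ for all $x\in X(K)$.
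\end{lemma}

\begin{proof}
Let $\cY/\cO$ be a smooth proper algebraic space whose generic fibre $Y$ is birational to $X$. Let $R$ be the local ring of $\cJ$ at the generic point of $J_0$. By properness we have a birational morphism $\Spec R\to\cY$. Let $y\in Y_0$ be the image of the closed point.

Choose an \'etale neighbourhood $(U,u)\to(\cY,y)$ with $U$ an integral affine scheme and with trivial residue field extension. The local ring $R'$ of $U\times_\cY\Spec R$ at the point over $u$ is a discrete valuation ring with residue field $k(J_0)$. It dominates $\cO_{U,u}$ and has the same fraction field. Since $\dim J_0=\dim Y_0$, the residue field extension has transcendence degree $\dim\cO_{U,u}-1$. As $J_0$ is not geometrically ruled, Abhyankar's theorem shows that $y$ has codimension one.

So $y$ is the generic point of $Y_0$. A separated noetherian algebraic space is a scheme near its points of codimension one, and we get $R=\cO_{\cY,y}$. Thus $\beta$ extends over $y$. It also extends over each point of codimension one of $Y$, because the corresponding valuation has a centre on the proper variety $X$. By purity, $\beta$ extends to every affine scheme \'etale over $\cY$.

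Let $x$ be a $K$-point of a common dense open subset of $X$ and $Y$. It extends to an $\cO$-point of $\cY$, which lifts to an affine \'etale chart because $\cO$ is henselian. Hence $\beta(x)$ comes from $\Br(\cO)=0$. Such points are dense in $X(K)$, and evaluation of $\beta$ is locally constant. So $\beta(x)=0$ for all $x\in X(K)$.
\end{proof}

\subsection{The K3 surface}
Write $n=p^2e+1$ with $e\ge1$.

\begin{lemma}\label{K3}
There is an ordinary K3 surface $S_0$ over $\bar\FF_p$ with a primitive, ample, globally generated line bundle $H$ such that $H^2=2e$.
\end{lemma}

\begin{proof}
Write $e-1=3a+b$ with $a\ge0$ and $b\in\{0,1,2\}$. Let $P\to\PP^1$ be the projective bundle of rank one quotients of $\cO_{\PP^1}^{\oplus(3-b)}\oplus\cO_{\PP^1}(1)^{\oplus b}$. Let $\xi$ be its tautological class and $f$ the class of a fibre. Then $P$ is toric and $-K_P=3\xi+(2-b)f$. Take a general $S_0\in|-K_P|$ and put $H=(\xi+af)|_{S_0}$.

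For $b\le1$ the class $-K_P$ is very ample. For $b=2$, the system $|\xi|$ is a small resolution of a quadric cone in $\PP^4$, and $S_0$ is a cubic section that misses the vertex. In every case $S_0$ is a smooth K3 surface by Bertini's theorem. The bundle $H$ is globally generated, $H^2=2e$, and $H\cdot f=3$.

Nonvanishing of Frobenius on $H^2$ of the structure sheaf is an open condition on $|-K_P|$. It holds for the toric boundary, which is Frobenius split. So $S_0$ is ordinary.

If $a>0$, then $\xi+af$ is ample. If $a=0$, the curves contracted by $|\xi|$ form a family of dimension $2-b$, and containing a given one imposes $3-b$ conditions on $|-K_P|$. A general $S_0$ contains none of them, so $H$ is again ample.

If $H$ is not primitive, it is divisible by $3$, because $H\cdot f=3$. Then $9\mid e$, so $b=2$ and $3\mid a+1$. Hence $(\xi-f)|_{S_0}=3E$ for a class $E$ with $E^2=0$ and $E\cdot\xi=1$. By Riemann--Roch $E$ is effective, so it is a line on $S_0\subset\PP^4$. But a line has self-intersection $-2$, a contradiction.
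\end{proof}

Descend $(S_0,H)$ to a finite field, which we enlarge as needed.

\begin{lemma}\label{lift}
For some $K$ there is a smooth projective lift $\cS/\cO$ of $S_0$ with an ample line bundle $\cL$ lifting $H^{\otimes p}$, such that $L=\cL_K$ is primitive on the geometric generic fibre.
\end{lemma}

\begin{proof}
By Deligne \cite{De}, the universal deformation ring of $S_0$ is $R=W[[t_1,\dots,t_{20}]]$, where $W$ is the Witt ring of the ground field. Moreover, the locus where a given nontrivial line bundle deforms is defined by one equation, which is not divisible by $p$. These constructions commute with extension of the perfect ground field. Let $f$ and $F$ be the equations for $H$ and $H^{\otimes p}$.

The obstruction to extending $H$ from $R/(f)$ to $R/f\fm$ lies in $H^2(S_0,\cO_{S_0})\otimes(f)/f\fm$, which is killed by $p$. Obstructions are additive under tensor product, so $H^{\otimes p}$ extends over $R/f\fm$. Thus $F=fu$ with $u\in\fm$ and $p\nmid u$. The ring $R/(u)$ is nonzero and flat over $W$. So there is a point $x\colon R\to\cO$ with $u(x)=0$, for some finite extension $K/\QQ_p$. By Grothendieck's existence theorem, $x$ defines a projective pair $(\cS,\cL)$. Put $S=\cS_K$.

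We claim that $f(x)\ne0$. Otherwise $F=fu$ vanishes on every lift $R\to\cO[\epsilon]$ of $x$. Then $\cL$ extends to every first-order deformation of $\cS/\cO$. So cup product with $c_1(L)$ is zero as a map $H^1(S,T_S)\to H^2(S,\cO_S)$. By Serre duality $c_1(L)=0$ in $H^1(S,\Omega^1_S)$. This is impossible in characteristic zero, since $L^2\ne0$.

Hence $H$ does not lift to $\cS$, even after a finite extension of $K$. Suppose that $L=jL'$ over a finite extension, with $j>1$. The bundle $L'$ extends to the smooth model, and its reduction satisfies $jL'_0=pH$. Since $H$ is primitive, $j=p$ and $L'_0=H$. This is a contradiction.
\end{proof}

\subsection{The hyperk\"ahler variety}
We have $L^2=2p^2e=2n-2$. So $|\cL|=\PP^n_\cO$, and its members have arithmetic genus $n$. The Mukai vector $(0,L,1-n)$ is primitive and has nonzero last entry. After enlarging $K$, choose a polarization of $S$ that is generic for this vector, and let $X$ be the corresponding moduli space of stable sheaves.

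By Mukai and Yoshioka \cite{Mu}, \cite[Theorem 8.1]{Yo}, $X$ is a smooth projective hyperk\"ahler variety of $K3^{[n]}$-type. Geometrically, its motive is a direct summand of a sum of Tate twists of motives of powers of $S$ \cite{Bu}. Enlarge $K$ so that the relevant correspondences are defined over it. Since $S$ has a smooth projective model, $X$ is then cohomologically good.

The stack of stable sheaves is a $\mathbb G_m$-gerbe over $X$. Let $\beta\in\Br(X)$ be its class. Let $\cU\subset|\cL|$ be the open set of geometrically integral curves. Its special fibre $U_0$ is nonempty. Indeed, a general member of $|pH|$ is irreducible by Bertini's irreducibility theorem. It is reduced because the divisors $jC$ with $j>1$ form finitely many families, of dimension $L^2/(2j^2)+1<n$.

Let $\cJ\to\cU$ be the relative $\Pic^0$ of the universal curve. It is smooth over $\cO$, and its special fibre $J_0$ is geometrically integral of dimension $2n$. Line bundles on integral curves are stable, so $\cJ_K$ is open in $X$. The relative Picard stack is a $\mathbb G_m$-gerbe over $\cJ$, and its class extends $\beta|_{\cJ_K}$.

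\begin{lemma}\label{notruled}
The variety $J_0$ is not geometrically ruled.
\end{lemma}

\begin{proof}
We adapt Bloch's $\ell$-adic version of Mumford's argument on zero-cycles \cite[Appendix to Lecture 1]{Bl}. Work over $\bar k$, with coefficients in $\bar\QQ_\ell$ for some $\ell\ne p$.

Since $S_0$ is ordinary, Frobenius has an eigenvector $\tau\in H^2(S_0)$ whose eigenvalue is a unit at some place above $p$. For a finitely generated field $F/\bar k$, put $H^i(F)=\varinjlim H^i(U)$, where $U$ runs over the smooth models of $F$. A class $z\in\mathrm{CH}_0(S_{0,F})$ spreads out to a correspondence on some $U\times S_0$, and so defines $z^*\tau\in H^2(F)$. This construction is additive in $z$ and compatible with field extensions.

Let $F=\bar k(J_0)$, and suppose $F=F_1(t)$. Let $T$ be a smooth affine model of $F_1$; it has dimension $2n-1$. Every $z$ extends to $T\times\mathbb A^1\times S_0$. So $z^*\tau$ comes from $H^2(T\times\mathbb A^1)=H^2(T)$. By Artin vanishing $H^{2n}(T)=0$. Hence
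\begin{equation}\label{vanish}
(z^*\tau)^n=0\qquad\text{for all }z\in\mathrm{CH}_0(S_{0,F}).
\end{equation}

The generic point of $J_0$ gives a curve $C\subset S_{0,F}$ and an $F$-point of $\Pic^0_C$. Since $\Br(F)$ is torsion, $N$ times this point is represented by a line bundle on $C$, for some $N>0$. Let $z$ be the first Chern class of that bundle, pushed forward to $S_{0,F}$.

The $n$-fold fibre power of the universal curve over $U_0$ is birational to $S_0^n$. Indeed, $n$ general points on an integral member impose independent conditions on $|pH|=\PP^n$. So over $F'=\bar k(S_0^n)$, the tautological points $x_1,\dots,x_n$ are independent generic points of the generic member of $|pH|$.

Fix a curve $\Delta\subset S_0$ that avoids the singular points of one integral member. Over a finite extension $F''/F'$, the generic member then has a smooth point $x_0$ lying on $\Delta$. The Abel map of degree $n$ is dominant for an integral curve of arithmetic genus $n$. Hence the divisor $x_1+\dots+x_n-nx_0$ defines a dominant map $\Spec F''\to J_0$, that is, an embedding $F\subset F''$. Under this embedding,
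\[
z=N([x_1]+\dots+[x_n]-n[x_0]).
\]
We have $x_0^*\tau=0$ in $H^2(F'')$, since $x_0$ factors through an affine curve. Likewise $(x_i^*\tau)^2=0$, since $x_i$ factors through an affine surface. So \eqref{vanish} gives
\[
N^n\,n!\;x_1^*\tau\cdots x_n^*\tau=0\quad\text{in }H^{2n}(F'').
\]
The map $H^{2n}(F')\to H^{2n}(F'')$ is injective. Therefore the nonzero class $\tau^{\boxtimes n}\in H^{2n}(S_0^n)$ is supported on a divisor.

By de Jong's alterations and the theory of weights, such a class lies in the image of a Gysin map from $H^{2n-2}(D)(-1)$, with $D$ smooth and projective. Enlarge $k$ so that this map is defined over $k$. All Frobenius eigenvalues on its image are divisible by $q$ as algebraic integers. But the eigenvalue of $\tau^{\boxtimes n}$ is a unit at a place above $p$. This is a contradiction.
\end{proof}

\subsection{A point where the Brauer class is nonzero}
We use the following results of Lichtenbaum \cite{Li}; see also \cite[\S8]{PS}. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $K$. Its \emph{index} $I$ is the greatest common divisor of the degrees of its closed points. Its \emph{period} $P$ is the least positive degree of a Galois-invariant divisor class. Then:
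\begin{itemize}
\item the image of the obstruction map $\Pic^0(C_{\bar K})^{\mathrm{Gal}(\bar K/K)}\to\Br(K)$ has order $P$;
\item either $I=P$, or $I=2P$ and $(g-1)/P$ is an odd integer.
\end{itemize}

\begin{lemma}\label{point}
If $K'/K$ is a finite extension with sufficiently large residue field, then there is a point $x\in X(K')$ with $\beta(x)\ne0$.
\end{lemma}

\begin{proof}
Rename $K'$ as $K$. The bundle $H$ is ample and globally generated, and $H^0(\cS,\cL)\to H^0(S_0,H^{\otimes p})$ is surjective because $H^1(S_0,H^{\otimes p})=0$. As $k$ is large, we can choose $s_1,s_2\in H^0(S_0,H)$ with finite common zero set $\Sigma$, and $t\in H^0(\cS,\cL)$ that vanishes nowhere on $\Sigma$. We may also assume $q>H^2\ge\#\Sigma$.

Let $\Phi$ be a binary form of degree $p$ over $\cO$ whose reduction is irreducible. Let $f\in H^0(\cS,\cL)$ lift $\Phi(s_1,s_2)$. Near each $z\in\Sigma$, trivialize $H$ and $\cL$ compatibly, and lift $s_1,s_2$ to functions $\tilde s_1,\tilde s_2\in\cO_{\cS,z}$. Then
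\begin{equation}\label{curve}
f=\Phi(\tilde s_1,\tilde s_2)+\pi u_z\qquad\text{with }u_z\in\cO_{\cS,z}.
\end{equation}
Replacing $f$ by $f+c\pi t$, with $c\in\cO$, replaces $u_z$ by $u_z+ct$. Since $q>\#\Sigma$, we can arrange that every $u_z$ is a unit. After a further change of $f$ by a multiple of $\pi^2$, Bertini's theorem lets us assume that $C=\{f=0\}\subset S$ is smooth. It is geometrically connected of genus $n$.

We claim that $p$ divides the index of $C$. Suppose $C$ has a point over an extension $E/K$ of degree prime to $p$, and let $v_E$ be the normalized valuation of $E$. The residue degree of $E/K$ is prime to $p$, so $\Phi$ has no nontrivial zero over the residue field of $E$. This has two consequences. The point reduces to some $z\in\Sigma$, and
\[
v_E(\Phi(a,b))=p\min(v_E(a),v_E(b))\qquad\text{for all }a,b\in E.
\]
Evaluating \eqref{curve} at the point now gives $p\mid v_E(\pi)$. But $v_E(\pi)$ is the ramification index of $E/K$, which is prime to $p$. This proves the claim.

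If $C$ had period $1$, Lichtenbaum's second statement would force $p=I=2$ and $n-1$ odd. This contradicts $p^2\mid n-1$. So the period exceeds $1$. By the first statement, some $x\in\Pic^0_C(K)\subset X(K)$ is not represented by a line bundle on $C$. This says exactly that $\beta(x)\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We have seen that $X$ is cohomologically good and of $K3^{[n]}$-type. Suppose that $X_{K'}$ is birational to a variety with good reduction. This remains true if we enlarge $K'$, so we may assume that Lemma \ref{point} applies. By Lemma \ref{notruled}, the triple $(X_{K'},\cJ_{\cO_{K'}},\beta)$ satisfies the hypotheses of Lemma \ref{obstruction}. Hence $\beta$ vanishes at every point of $X(K')$. This contradicts Lemma \ref{point}.
\end{proof}

\end{document}
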